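# Strictly ergodic $C^\infty$ diffeomorphisms with positive entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Herman asked whether a diffeomorphism with positive topological entropy can be strictly ergodic, that is, minimal and uniquely ergodic. We construct $C^\infty$ examples with any prescribed positive entropy in every dimension at least four. We also construct minimal $C^\infty$ diffeomorphisms with positive entropy in dimension three, the lowest possible dimension.

## 1. Introduction

In the late 1970s Herman asked whether, for diffeomorphisms, positive topological entropy is compatible with minimality or with strict ergodicity ([K1, p. 141]; see also [K2]). The main previous results are the following.

- Katok [K1] proved that a $C^{1+\alpha}$ surface diffeomorphism with positive entropy has a horseshoe. It is therefore neither minimal nor uniquely ergodic.
- Herman [He] constructed a minimal analytic diffeomorphism with positive entropy on a 4-manifold. It is not uniquely ergodic.
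- Strictly ergodic examples with positive entropy exist among subshifts [HK, Gr]. Béguin, Crovisier and Le Roux [BCL], extending work of Rees [Re], constructed such examples among homeomorphisms of manifolds.
- Sun [Su] proved that a skew product diffeomorphism with positive entropy, two-dimensional fibres and a zero-entropy base is never uniquely ergodic.
- Lin and Tian [LT] recently disproved Katok's intermediate entropy conjecture. Their $C^\infty$ counterexamples have an isolated strictly ergodic Cantor set of positive entropy. They also have infinitely many fixed points, so they are neither minimal nor uniquely ergodic.

To our knowledge, no smooth uniquely ergodic diffeomorphism with positive entropy was known in any dimension, and no minimal one was known in dimension three. Write $\mathbb T=\mathbb R/\mathbb Z$.

**Theorem A.** *Let $N$ be a closed connected manifold of dimension at least $3$, and let $h>0$. There is a minimal, uniquely ergodic $C^\infty$ diffeomorphism $f$ of $\mathbb T\times N$ with $h_{\rm top}(f)=h$.*

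**Theorem B.** *Let $N$ be a closed connected surface, and let $h>0$. There is a minimal $C^\infty$ diffeomorphism $f$ of $\mathbb T\times N$ with $h_{\rm top}(f)\ge h$.*

Theorem A answers Herman's question, for instance on $\mathbb T^4$. It also shows that a smooth diffeomorphism need not have any invariant measure of zero entropy.

The dimension in Theorem B is optimal by [K1]. Our examples are skew products over circle diffeomorphisms, and within that class the dimension in Theorem A is optimal by [Su]. We do not decide whether unique ergodicity is possible for other diffeomorphisms of 3-manifolds, or for volume-preserving diffeomorphisms.

### Method

We use the idea of *control at any scale with a long sparse tail*, due to Bochi, Bonatti and Díaz [BBD]. They build one orbit of a given system. At each scale its averages are controlled outside a set of times, the tail. The tail is long enough to spread the orbit over the whole space and sparse enough not to disturb the averages.

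We impose this structure on all orbits at once, building the diffeomorphism together with the tails. One period at a new scale contains two very long passages, governed by a fibre map $W$ and by $W^{-1}$. A small drift forces every orbit to have controlled averages during these passages. The rest of the period is the tail, whose length is fixed before the length of the passages.

The tail makes every orbit visit a prescribed open set. It also performs prescribed diffeomorphisms of the fibre. Over some base points the two passages then cancel, which leaves room for the next tail. Over others they combine into a commutator $\eta^{-1}W^{-1}\eta W$, which retains the entropy of both.

Several other ideas are borrowed. The use of periodic approximations and Baire's theorem follows [AK, FH]. The selection of typical words follows [HK, Gr]. A drift that vanishes on a prescribed set is used in [LT]. The conjugation trick in Lemma 4 is due to Berger, Gourmelon and Helfter [BGH].

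Apart from textbook facts, the proof uses two theorems about a closed connected manifold.

- **(Y)** Topological entropy is upper semicontinuous on the space of $C^\infty$ diffeomorphisms with the $C^\infty$ topology (Yomdin [Yo], Newhouse [Ne]).
- **(T)** The group of $C^\infty$ diffeomorphisms isotopic to the identity is simple (Thurston [Th]; see [Ba, Chapter 2]).

"Measure" means Borel probability measure. We often use the following elementary fact.

- **(M)** If $f_n\to f$ uniformly and $\nu_n$ is $f_n$-invariant, then every weak$^*$ limit of $(\nu_n)$ is $f$-invariant.

## 2. Stages and the inductive step

Fix $h>0$ and a closed connected manifold $N$ of dimension $d\ge2$. Put $M=\mathbb T\times N$, and fix a metric inducing the weak$^*$ topology on the measures on $M$.

Let $G$ be the group of $C^\infty$ diffeomorphisms of $N$ smoothly isotopic to the identity. For families $(A_t)$ in $G$, smoothness and $C^r$ distances refer to the map $(t,x)\mapsto A_tx$. The *support* of a family is the closure of $\{t:A_t\ne\mathrm{id}\}$. In a product $\prod_k$, factors with larger $k$ stand on the left. The flow of a vector field $X$ is denoted by $\phi_X^t$.

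Put $\mathbb T_q=\mathbb R/q\mathbb Z$. A *skew product* is a diffeomorphism $(t,x)\mapsto(b(t),F_tx)$ from $\mathbb T_q\times N$ to $\mathbb T_{q'}\times N$ with all $F_t\in G$. A *loop* is a smooth family $(A_t)_{t\in\mathbb R}$ in $G$ with support in $(0,1)$. Given coprime integers $p$ and $q\ge1$, a loop defines a skew product of $\mathbb T_q\times N$:
$$g_A(t,x)=(t+p,\;A_tx),\qquad t\in[0,q).$$

### Horseshoes

Let $\mathbb I=[-1,1]$. Consider a chart identifying a neighbourhood of $\mathbb I^d$ with an open subset of $N$, with coordinates $(u,s,y)\in\mathbb R\times\mathbb R\times\mathbb R^{d-2}$. We say that $R\in G$ has an *$m$-horseshoe* in this chart if there are affine bijections $a_j,b_j$ of $\mathbb R$, for $1\le j\le m$, such that:

- the intervals $a_j(\mathbb I)$ are pairwise disjoint and lie in $(-1,1)$, and the same holds for the intervals $b_j(\mathbb I)$;
- $R(a_ju,s,y)=(u,b_js,y)$ for all $(u,s,y)$ in a neighbourhood of $\mathbb I^d$.

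For a word $\omega=\omega_0\dots\omega_{n-1}$ put $a_\omega=a_{\omega_0}\circ\dots\circ a_{\omega_{n-1}}$ and $b_\omega=b_{\omega_{n-1}}\circ\dots\circ b_{\omega_0}$. Then
$$R^n(a_\omega u,s,y)=(u,b_\omega s,y).$$
More generally, if two maps have an $m_1$-horseshoe and an $m_2$-horseshoe in the same chart, their composition has an $m_1m_2$-horseshoe.

Let $\Lambda$ be the set of points whose full $R$-orbit stays in $\bigcup_ja_j(\mathbb I)\times\mathbb I^{d-1}$. Itineraries identify $R|_\Lambda$ with $\text{shift}\times\mathrm{id}$ on $\{1,\dots,m\}^{\mathbb Z}\times\mathbb I^{d-2}$.

### Stages

**Definition.** A *stage* is a diffeomorphism $f=Hg_AH^{-1}$ of $M$, where $H:\mathbb T_q\times N\to M$ is a skew product and $A$ is a loop, together with the following data.

1. A map $R\in G$ such that $A_t=R$ near $t=\frac14$, $A_t=\mathrm{id}$ near $t=\frac12$, and $A_t=R^{-1}$ near $t=\frac34$.
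2. An $m$-horseshoe of $R$ in some chart.
3. If $d\ge3$, a Morse function $\Phi:N\to\mathbb R$ such that $\Phi\circ R=\Phi$, $\Phi=y_1$ near $\mathbb I^d$, and $0$ is a regular value.

The *rate* of the stage is $(\log m)/q$. It is a lower bound for $h_{\rm top}(f)$. The stage *sees* an open set $O$ if $O$ meets $H((\frac12+\mathbb Z)\times N)$. For $d\ge3$, its *core* is the compact invariant set
$$H\big((\{\tfrac14,\tfrac34\}+\mathbb Z)\times\Omega\big),\qquad \Omega=\Lambda\cup\operatorname{Crit}\Phi .$$

Stages of arbitrarily large rate exist. Let $(r_\lambda)_{0\le\lambda\le1}$ be a compactly supported isotopy of $\mathbb R^2$ from the identity to Smale's affine horseshoe map. In a chart $\mathbb R^d\subset N$ put $R_0(u,s,y)=(r_{\chi(y)}(u,s),y)$, where $\chi$ is a bump function equal to $1$ near $\mathbb I^{d-2}$. If $d\ge3$, extend $y_1$ from a large ball containing the support of $R_0$ to a Morse function having $0$ as a regular value. Now take $R=R_0^j$, $p=0$, $q=1$, and any loop satisfying condition 1. The rate is $j\log2$.

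**Proposition 1.** *Let $f$ be a stage of rate greater than $h$. Let $\mathcal U$ be a $C^\infty$ neighbourhood of $f$, let $O\subset M$ be open and nonempty, and let $\varepsilon>0$. There is a stage $f'\in\mathcal U$ such that:*

- *(a) the rate of $f'$ is greater than $h$;*
- *(b) $f'$ sees $O$, and if $f$ sees $O$ then every $f'$-orbit meets $O$.*

*If $d\ge3$, then in addition:*

- *(c) $h_{\rm top}(f')<h+\varepsilon$;*
- *(d) every $f'$-invariant measure is within $\varepsilon$ of an $f$-invariant measure on the core of $f$;*
- *(e) any two $f'$-invariant measures on the core of $f'$ are within $\varepsilon$ of each other.*

**Proof of Theorems A and B.** Let $\mathcal X$ be the closure in $\operatorname{Diff}^\infty(M)$ of the set of stages of rate greater than $h$. It is a nonempty Baire space. By (Y), each of its elements has entropy at least $h$.

For a nonempty open set $O$ and $\varepsilon>0$, consider three conditions on a diffeomorphism:

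1. every orbit meets $O$;
2. the set of invariant measures has diameter less than $4\varepsilon$;
3. the topological entropy is less than $h+\varepsilon$.

They are open conditions, by compactness of $M$, by (M) and by (Y) respectively.

An open set that meets $\mathcal X$ contains a stage $f$ of rate greater than $h$. Apply Proposition 1 twice to get stages $f'$ and $f''$ in the same open set. Then $f''\in\mathcal X$ by (a), and $f''$ satisfies condition 1 by (b). If $d\ge3$, it satisfies condition 3 by (c). It also satisfies condition 2, by (e) for $f'$ and (d) for $f''$.

Let $O$ run through a countable basis, let $\varepsilon=1/j$ with $j\to\infty$, and apply Baire's theorem. A generic element of $\mathcal X$ is minimal. If $d\geq3$, it is also uniquely ergodic and has entropy exactly $h$. ∎

## 3. A normal form and the tail lemma

**Lemma 2.** *Let $g(t,x)=(t+p,F_tx)$ be a skew product of $\mathbb T_q\times N$, with $p,q$ coprime, and write $g^q(t,x)=(t,\Pi_tx)$. Suppose that $\Pi_t=\mathrm{id}$ near $t=0$. Then $A=\Pi|_{[0,1]}$, extended by the identity, is a loop. Moreover $g=Hg_AH^{-1}$ for a skew product $H$ that covers the identity of $\mathbb T_q$ and is the identity on $[0,\frac78]\times N$.*

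*Proof.* The case $q=1$ is trivial, so let $q\ge2$. Choose $j$ with $jp\equiv1\pmod q$. The iterate $g^j$ conjugates $\Pi_t$ to $\Pi_{t+1}$. Hence, for some $0<\kappa<1/16$, we have $\Pi_t=\mathrm{id}$ within distance $2\kappa$ of $0$ and of $1$.

Let $P=(-\kappa,1+\kappa)$. Define $H$ over $P$ to be the identity for $t\le1-2\kappa$, and to be $g^jg_A^{-j}$ for $t\ge 1-\kappa$. Interpolate by a smooth path in $G$. Then $g^qH=Hg_A^q$ over $P$, because the two return maps agree over $P$ and are trivial wherever $H$ is not.

The map $g^iHg_A^{-i}$, defined over $P+ip$, therefore depends only on $i$ modulo $q$. The intervals $P+ip$ cover $\mathbb T_q$. Their overlaps are the intervals $(1-\kappa,1+\kappa)+ip$, and there both definitions equal $g^{i+j}g_A^{-i-j}$. So these maps glue to the required conjugacy. ∎

Call a vector field $X$ on $N$ *dilatable* if $[X,Z]=X$ for some vector field $Z$. In that case
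$$\phi_X^{\beta}=\phi_Z^{T}\circ\phi_X^{e^{-T}\beta}\circ\phi_Z^{-T}\qquad(\beta,T\in\mathbb R).\tag{1}$$
Scalar multiples of dilatable fields, and their images under diffeomorphisms, are dilatable.

**Lemma 3.** *Every vector field on $N$ is a finite sum of dilatable fields. Every element of $G$ is a finite product of time-one maps of dilatable fields.*

*Proof.* On $(-1,1)$ let $w(x)=\sinh\frac{x}{1-x^2}$. The function $\xi=1/w'$, extended by zero, is smooth on $\mathbb R$. The function
$$\xi w=\frac{(1-x^2)^2}{1+x^2}\tanh\frac{x}{1-x^2}$$
also extends smoothly to $\mathbb R$.

By a partition of unity, it suffices to decompose a field $a\,\partial_1$ in a chart $\mathbb R^d$, with $a$ compactly supported in $(-1,1)^d$. After multiplying $a$ by a small constant, we may assume that $\alpha(x)=\xi(x_1)+a(x)$ is positive for $|x_1|<1$. Write $x=(x_1,x')$, and for $|x_1|<1$ put
$$\zeta(x)=\alpha(x)\int_0^{x_1}\frac{dt}{\alpha(t,x')}.$$
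Near $x_1=\pm1$ this equals $(\xi w)(x_1)+\xi(x_1)c_\pm(x')$, with $c_\pm$ smooth. So $\zeta$ extends smoothly to $\mathbb R^d$, and $\alpha\,\partial_1\zeta-\zeta\,\partial_1\alpha=\alpha$ everywhere.

Let $\chi(x')$ be a bump function equal to $1$ on $\mathbb I^{d-1}$. Then $[\chi\alpha\,\partial_1,\zeta\,\partial_1]=\chi\alpha\,\partial_1$. Cutting off $\zeta$ away from the support of $\chi\alpha$ shows that $\chi\alpha\,\partial_1$ is dilatable on $N$. The case $a=0$ shows that $\chi\xi\,\partial_1$ is dilatable. The difference of these two fields is $a\,\partial_1$.

Finally, the finite products of time-one maps of dilatable fields form a nontrivial normal subgroup of $G$. By (T) this subgroup is $G$. ∎

Put $\Theta=\{0,\frac14,\frac12,\frac34\}$. The next lemma says that a slow passage through an interval can perform prescribed fibre maps. These maps may depend on the phase $\sigma$ of the passage.

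**Lemma 4 (tail lemma).** *Let $(E_\sigma)$ be a smooth family in $G$, defined for $\sigma$ near $\Theta$. Let $I$ be an open interval, $r\ge1$ and $\varepsilon>0$. For every sufficiently small $\lambda>0$ and every $t_0\in\mathbb R$, there is a smooth family $(B_t)_{t\in\mathbb R}$ in $G$, supported in $I$ and $\varepsilon$-close to the identity in $C^r$, such that*
$$\prod_{k\in\mathbb Z}B_{t_0+\lambda(\sigma+k)}=E_\sigma$$
*for all $\sigma$ in some neighbourhood of $\Theta$. This neighbourhood may depend on $\lambda$.*

*Proof.* **Matching jets.** We first find a finite product
$$P_\sigma=\phi_{X_l}^{\beta_l(\sigma)}\circ\dots\circ\phi_{X_1}^{\beta_1(\sigma)},$$
with $X_i$ dilatable and $\beta_i$ smooth and supported in $(-\frac18,\frac78)$, such that $E_\sigma P_\sigma^{-1}$ agrees with the identity to order $r$ in $\sigma$ at each $\sigma_0\in\Theta$. We treat the four points separately, using functions $\beta_i$ supported near $\sigma_0$.

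Order $0$ is achieved by the second assertion of Lemma 3, with $\beta_i=1$ near $\sigma_0$. Suppose that order $j-1$ has been achieved. The $j$-th Taylor coefficient of $E_\sigma P_\sigma^{-1}$ at $\sigma_0$ is then a vector field. Write it as a sum of dilatable fields $X'_i$. Multiply $P_\sigma$ on the left by $\prod_i\phi_{X_i'}^{\beta(\sigma)}$, where $\beta(\sigma)=(\sigma-\sigma_0)^j$ near $\sigma_0$. This achieves order $j$.

**Realizing $P_\sigma$.** Choose $3l+1$ disjoint open subintervals of $I$, ordered from left to right. We use three consecutive ones for each factor $\phi_X^{\beta(\sigma)}$, following (1) with $T=\lambda^{-1/2}$.

On the first and the third, put
$$B_t=\phi_Z^{\mp T(\chi(t+\lambda)-\chi(t))},$$
with the minus sign on the first. Here $\chi$ is a fixed smooth function that passes from $0$ to $1$ within a compact part of the subinterval. Along any progression of step $\lambda$ the product telescopes to $\phi_Z^{\mp T}$. The $C^r$ distance to the identity is $O(\lambda^{1/2})$.

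On the second, choose $t_1\in t_0+\lambda\mathbb Z$ within $\lambda$ of the midpoint, and put
$$B_t=\phi_X^{e^{-T}\beta((t-t_1)/\lambda)}.$$
For $\sigma\in(-\frac18,\frac78)$ the product is $\phi_X^{e^{-T}\beta(\sigma)}$. The $C^r$ distance to the identity is $O(e^{-T}\lambda^{-r})$.

Both bounds tend to $0$ with $\lambda$, uniformly in $t_0$. Fix any sufficiently small $\lambda$.

**The remainder.** Using a Riemannian exponential map, write $E_\sigma P_\sigma^{-1}(x)=\exp_xV_\sigma(x)$ for $\sigma$ near $\Theta$. The family of vector fields $V_\sigma$ vanishes to order $r$ on $\Theta$. Cut it off in $\sigma$ at scale $\rho$ around $\Theta$. The result $\widetilde V_\sigma$ equals $V_\sigma$ near $\Theta$ and has $C^r$ norm $O(\rho)$.

On the last subinterval put $B_t(x)=\exp_x\widetilde V_{(t-t_1)/\lambda}(x)$, with $t_1\in t_0+\lambda\mathbb Z$ near its midpoint. The $C^r$ distance to the identity is $O(\rho\lambda^{-r})$. For small $\rho$ this is a family in $G$ as close to the identity as required. The total product is $E_\sigma$ near $\Theta$. ∎

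## 4. Proof of Proposition 1

We use $H$ to identify $M$ with $\mathbb T_q\times N$ and $f$ with $g_A$. The sets $O$ and $\mathcal U$ and the metric on measures are transported accordingly. When $d=2$, all statements involving $\Phi$ are omitted.

The construction depends on a large integer $n$, the length of the controlled passages. It is chosen last.

### Step 0. Preparing the visit to $O$

This step is needed only if $f$ sees $O$. In that case $O$ contains a set $(J+i_0)\times V_0$. Here $i_0\in\mathbb Z$, the set $V_0\subset N$ is open and nonempty, and $J$ is a small open interval near $\frac12$ on which $A_t=\mathrm{id}$. We take $\frac12\notin\overline J$.

The group $G$ is path connected and acts transitively on the compact manifold $N$. So there is a loop $(S_t)$, supported in $J$, with $\bigcup_{t\in J}S_t^{-1}(V_0)=N$. Extend it $1$-periodically, and let $\widehat S(t,x)=(t,S_tx)$. This map commutes with $g_A$ and fixes the core pointwise.

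Replace $H$ by $H\widehat S$. Now $O$ meets every segment $(J+i_0)\times\{x\}$. By compactness there is $c_0>0$ such that
$$\text{each segment }(J+i_0)\times\{x\}\text{ has a subsegment of length }c_0\text{ inside }O.\tag{2}$$

### Step 1. Selecting words with controlled averages

Let $\theta_+$ and $\theta_-$ be the uniform measures on the finite subsets $\frac14+\mathbb Z$ and $\frac34+\mathbb Z$ of $\mathbb T_q$. Let $\mu_*$ be the uniform Bernoulli measure on $\Lambda\cap\{y=0\}$. Choose an open neighbourhood $\mathcal N$ of $\mu_*$ so small that
$$\mathcal Q=\big\{\tfrac12(\theta_+\otimes\mu_++\theta_-\otimes\mu_-):\mu_\pm\in\mathcal N\big\}$$
has diameter less than $\varepsilon/2$.

Choose $h_*$ with $qh<h_*<\min\{\log m,\,q(h+\varepsilon)\}$. Given $j\geq1$ and $\gamma>0$, call a word *typical* if each word of length $j$ occurs in it with frequency within $\gamma$ of $m^{-j}$. By the law of large numbers, at least half of the words of length $\ell$ are typical when $\ell$ is large.

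Let $\mathcal G$ be a set of $\lceil e^{\ell h_*}\rceil$ typical words of length $\ell$. Let $\Sigma$ be the subshift formed by all shifts of bi-infinite concatenations of words of $\mathcal G$. Every invariant measure on $\Sigma$ gives each cylinder of length $j$ a mass within $\gamma+O(j/\ell)$ of $m^{-j}$. We take $j$ large, $\gamma$ small, and then $\ell$ large. Then all invariant measures on $\Sigma\times\{0\}\subset\Lambda$ lie in $\mathcal N$, and
$$qh<\tfrac1\ell\log\#\mathcal G<q(h+\varepsilon).\tag{3}$$

Let $\mathcal L$ be the set of words of length $\ell'$ occurring in $\Sigma$. For $0<\rho<1$ put
$$\Gamma=\bigsqcup_{\omega\in\mathcal L}\Gamma_\omega,\qquad \Gamma_\omega=a_\omega(\mathbb I)\times\mathbb I\times[-\rho,\rho]^{d-2}.$$
Let $\Lambda_\Gamma\subset\Lambda$ be the maximal $R$-invariant subset of $\Gamma$. As $\ell'\to\infty$ and $\rho\to0$, it decreases to $\Sigma\times\{0\}$. Its entropy is at most $\frac1{\ell'}\log\#\mathcal L$, which tends to $h_{\rm top}(\Sigma)\le\frac1\ell\log\#\mathcal G$. We can therefore fix $\ell'$ and $\rho$ so that
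$$h_{\rm top}(R|_{\Lambda_\Gamma})<q(h+\varepsilon),\quad\text{and every $R$-invariant measure on $\Gamma$ lies in }\mathcal N.\tag{4}$$

Fix $\omega_*\in\mathcal G$, and let $z=(u_*,s_*,0)$ be the periodic point whose itinerary repeats $\omega_*$. Its orbit lies in the interior of $\Gamma$.

### Step 2. A drift that removes the other invariant measures

If $d=2$, put $\widehat R=R$, let $U\subset\Gamma$ be an open square centred at $z$, call its sup-norm radius $\kappa$, and go to Step 3.

Suppose $d\ge3$. Take a Riemannian metric that is Euclidean near $\mathbb I^d$, and a smooth function $\varphi\ge0$ on $N$ whose zero set is $\Gamma$. For $\delta>0$ put
$$Y=\varphi\,\nabla\Phi,\qquad \widehat R=R\circ\phi_Y^\delta .$$
Using the isotopy $(\phi_Y^t)_{0\le t\le\delta}$, modify $A$ near $\frac14$ and $\frac34$ to a loop $\widehat A$ equal to $\widehat R$ near $\frac14$ and to $\widehat R^{-1}$ near $\frac34$. With fixed cutoff functions, $\widehat A\to A$ as $\delta\to0$. Fix $\delta$ so that $g_{\widehat A}$ is in the interior of $\mathcal U$. (For $d=2$ we use $\widehat A=A$.)

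The function $\Delta=\Phi\circ\widehat R-\Phi$ is nonnegative. Its zero set is $\Gamma\cup\operatorname{Crit}\Phi$, and $\widehat R=R$ on that set. Its integral against any $\widehat R$-invariant measure is zero. Since $\operatorname{Crit}\Phi$ is finite and invariant, we conclude that
$$\text{every $\widehat R$-invariant measure is $R$-invariant and is carried by }\Lambda_\Gamma\cup\operatorname{Crit}\Phi.\tag{5}$$

The next lemma says that an orbit starting near $z$ cannot return near $z$ once it has drifted.

**Lemma 5.** *There is an open cube $U\subset\Gamma$ centred at $z$ with the following property. For every $n\geq1$, if $x\in U$ and $\widehat R^nx\in U$, then $\widehat R^jx\in\Gamma$ for $0\le j\le n$.*

*Proof.* For $\omega\in\mathcal L$ choose an open neighbourhood $V_\omega$ of $\Gamma_\omega$ in the chart, so small that:

- (i) $V_\omega$ does not meet $a_{\omega'}(\mathbb I)\times\mathbb R^{d-1}$ for any word $\omega'\ne\omega$ of length $\ell'$;
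- (ii) on $V_\omega$ we have $\Phi=y_1$ and $\widehat R(u,s,y)=(a_{\omega_0}^{-1}u,\,b_{\omega_0}s,\,y')$, where $y'$ differs from $y$ at most in its first coordinate.

Condition (ii) can be met because $Y$ vanishes on $\Gamma$ and equals $\varphi\,\partial_{y_1}$ nearby. Let $V=\bigcup V_\omega$.

Since $0$ is a regular value of $\Phi$, the set $\{\Phi=0,\ \Delta=0\}$ lies in $\Gamma$. By compactness, $\{|\Phi|\le\kappa,\ \Delta\le2\kappa\}\subset V$ for small $\kappa>0$. Let $U$ be the open cube of sup-norm radius $\kappa$ centred at $z$. Decrease $\kappa$ so that $U\subset\Gamma$.

Suppose that $x$ and $\widehat R^nx$ lie in $U$, and put $x_j=\widehat R^jx$. The sequence $\Phi(x_j)$ is nondecreasing, and its first and last terms lie in $(-\kappa,\kappa)$. Hence $x_j\in V$ for $0\le j\le n$. By (ii), the $y$-coordinates of $x_j$ lie in $(-\kappa,\kappa)\subset[-\rho,\rho]$. By forward induction, its $s$-coordinate lies in $\mathbb I$.

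Each $a_i$ maps the set $\bigcup_{|\omega'|=\ell'}a_{\omega'}(\mathbb I)$ into itself. By backward induction from $x_n$, the $u$-coordinate of every $x_j$ lies in this set. Condition (i) now gives $x_j\in\Gamma$. ∎

### Step 3. The new return map

Let $K_0\subset K\subset U$ be the closed cubes centred at $z$ of radii $\kappa/4$ and $\kappa/2$. Choose $\eta\in G$ that is the identity outside $K$, preserves the coordinates $y$, and equals near $K_0$ the quarter turn of the $(u,s)$-plane about $(u_*,s_*)$. One can rotate by an angle depending on $y$ and on the distance to $(u_*,s_*)$. The map $\eta$ does not depend on $n$.

For a large multiple $n$ of $\ell$, put
$$W=\widehat R^{\,n},\qquad R'=\eta^{-1}W^{-1}\eta W .$$
Call $x\in N$ *controlled* if $\widehat R^jx\in\Gamma$ for $0\le j\le n$.

**The new horseshoe.** Fix $j_0$ such that $a_{\omega_*}^{j_0}(\mathbb I)$ and $b_{\omega_*}^{j_0}(\mathbb I)$ lie in the open intervals of radius $\kappa/4$ about $u_*$ and $s_*$ respectively. Consider the words $\omega$ of length $n$ that are concatenations of words of $\mathcal G$ and that begin and end with $j_0$ copies of $\omega_*$. Their number is
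$$m_n=(\#\mathcal G)^{n/\ell-2j_0}.$$

Being connected, $U$ lies in $\Gamma_\varpi$, where $\varpi$ consists of the first $\ell'$ letters of $\omega_*\omega_*\cdots$. The word $\omega\varpi$ occurs in $\Sigma$. Hence, for $(u,s,y)\in U$, the point $(a_\omega u,s,y)$ is controlled, and $W$ maps it to $(u,b_\omega s,y)$.

Translate and rescale the chart so that $K_0$ becomes $\mathbb I^d$. In this new chart $W$ has an $m_n$-horseshoe. Denote its branches by $\tilde a_\omega,\tilde b_\omega$. Near the cube we have $\eta(u,s,y)=(-s,u,y)$, so
$$\eta^{-1}W^{-1}\eta\,(\tilde b_\omega u,s,y)=\big(u,\,-\tilde a_\omega(-s),\,y\big).$$
Thus $\eta^{-1}W^{-1}\eta$ has an $m_n$-horseshoe in the same chart, and $R'$ has an $m_n^2$-horseshoe. Let $\Lambda'$ be its invariant set.

A point $x\in\Lambda'$ has its first coordinate in some $\tilde a_\omega(\mathbb I)$ and its second in some $-\tilde a_{\omega'}(\mathbb I)$. Therefore both $x$ and $\eta x$ are controlled.

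**The new invariant function** (for $d\ge3$). By Lemma 5, $\Phi\circ W=\Phi$ on $U\cap W^{-1}U$. So there is a well-defined submersion on $U\cup W^{-1}U$ that equals $\Phi$ on $U$ and $\Phi\circ W$ on $W^{-1}U$. Put
$$\Xi=K\cup W^{-1}K .$$
Choose a Morse function $\Phi'$ on $N$ that agrees with this submersion near $\Xi$ and has $0$ as a regular value.

The map $\eta$ is supported in $K$ and preserves $\Phi$ there. The map $W^{-1}\eta W$ is supported in $W^{-1}K$ and preserves $\Phi\circ W$ there. Both therefore preserve $\Phi'$, whatever its values outside $\Xi$. Hence $\Phi'\circ R'=\Phi'$.

To move the critical points of $\Phi'$, we show that $N\setminus\Xi$ is connected. By Lemma 5, every point of $K\cap W^{-1}K$ is controlled. Sort these points by the sequence of boxes $\Gamma_\omega$ visited at times $0,\dots,n$. Since $\widehat R$ is affine on each box, this expresses $K\cap W^{-1}K$ as a finite disjoint union of compact convex subsets of the chart.

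Write $H_i(N|C)$ for the homology group $H_i(N,N\setminus C)$. If $C$ is compact and convex in some chart, excision gives $H_i(N|C)=0$ for $i\ne d$. The same then holds for finite disjoint unions of such sets. As $d\ge3$, both outer terms vanish in the Mayer–Vietoris sequence
$$H_2(N|K\cap W^{-1}K)\to H_1(N|\Xi)\to H_1(N|K)\oplus H_1(N|W^{-1}K).$$
Thus $H_1(N,N\setminus\Xi)=0$. Since $N$ is connected, so is $N\setminus\Xi$.

In the old chart, let $z_1$ be obtained from $z$ by setting $y_1=3\kappa/4$. This point lies outside $K$ and is fixed by $W$, and its orbit lies in the interior of $\Gamma$. So it has a neighbourhood in $N\setminus\Xi$ consisting of controlled points.

A compactly supported diffeomorphism of the connected manifold $N\setminus\Xi$ moves the finite set $\operatorname{Crit}\Phi'$ into this neighbourhood. After composing $\Phi'$ with its inverse, all critical points are controlled and are fixed by $\eta$. Finally, multiply $\Phi'$ by $4/\kappa$, so that it equals $y_1$ in the new chart.

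The map $R'$, its horseshoe and $\Phi'$ now satisfy conditions 2 and 3 in the definition of a stage. The set $\Omega'=\Lambda'\cup\operatorname{Crit}\Phi'$ is $R'$-invariant, and
$$x\text{ and }\eta x\text{ are controlled for every }x\in\Omega'.\tag{6}$$

### Step 4. Realizing $R'$ by a small perturbation

For a loop $B$ and a smooth $1$-periodic function $v\ge0$, regarded as a vector field on $\mathbb T_q$, put
$$g_{B,v}(t,x)=\big(\phi_v^{1/q}(t)+p,\;B_tx\big),\qquad t\in[0,q).$$
The $q$-th iterate of the base map is $\phi_v^1$. Since $g_{\widehat A,0}=g_{\widehat A}$, there are $r$ and $\varepsilon_0>0$ such that $g_{B,v}\in\mathcal U$ whenever $\|v\|_{C^r}\le\varepsilon_0$ and $B$ is $\varepsilon_0$-close to $\widehat A$ in $C^r$.

**The base.** Choose disjoint compact intervals $I_1<\dots<I_5$ in $(0,1)$, disjoint from $J$, such that:

- $\widehat A=\mathrm{id}$ on $[0,\max I_1]\cup I_3\cup[\min I_5,1]$;
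- $\widehat A=\widehat R$ on $I_2$, and $\frac14\in\operatorname{int}I_2$;
- $\widehat A=\widehat R^{-1}$ on $I_4$, and $\frac34\in\operatorname{int}I_4$.

Choose smooth functions $\chi_i$ with values in $[0,1]$ and support in $\operatorname{int}I_i$. For odd $i$, require $\chi_i=1$ on an open interval $I_i'$. Require also $\chi_2^{-1}(1)=\{\frac14\}$ and $\chi_4^{-1}(1)=\{\frac34\}$. Define $v$ on $[0,1]$ by
$$v=c\Big(1-\sum_{i=1}^5\alpha_i\chi_i\Big),\qquad 0\le\alpha_i<1 .$$

Fix $c>0$ such that $q/c$ is an integer and $p\,(q/c)\equiv-1\pmod q$. Take it so small that:

- $\|v\|_{C^r}\le\varepsilon_0$ for all choices of the $\alpha_i$;
- each $I_i$ lies in $(c,1-c)$ and contains $[c(k_i-1),c(k_i+1)]$ for some integer $k_i$;
- the projection of $O$ to $\mathbb T_q$ contains an interval of length $2c$;
- $2c<c_0$, if Step 0 was used.

The extra time needed to cross $I_i$ is
$$n_i=\int_{I_i}\Big(\frac1v-\frac1c\Big)dt .$$
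It depends only on $\alpha_i$. It increases continuously from $0$ to $\infty$ as $\alpha_i$ runs through $[0,1)$, because the smooth function $1-\chi_i$ has a zero. So we may prescribe the $n_i$ to be any nonnegative integers. We take $n_2=n_4=n$. The integers $n_1,n_3,n_5$ are fixed below, independently of $n$.

Put
$$\tau(t)=\int_0^t\frac{dt'}{v(t')},\qquad L=\tau(1)=\frac1c+\sum_i n_i,\qquad q'=qL,\qquad p'=pL+\frac1q .$$
By the choice of $c$, both $q'$ and $p'$ are integers, and $qp'-pq'=1$. The map $\tau:\mathbb T_q\to\mathbb T_{q'}$ conjugates the base map of $g_{B,v}$ to the translation by $p'$.

Let $B$ be a loop supported in $[c,1-c]$. For $|\sigma|<1$, let $\Pi_\sigma$ be the fibre map of $g_{B,v}^{q'}$ over $\tau^{-1}(\sigma)$. In one period, the orbit of $\sigma$ in $\mathbb T_{q'}$ visits each point of $\sigma+\mathbb Z$ exactly once. The fibre map is trivial except possibly at the points $\sigma+k\in[1,L-1]$, and these have $0<k<L$. Since $qp'\equiv1\pmod{q'}$, such a point is visited at time $kq<q'$. They are thus visited in increasing order, and
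$$\Pi_\sigma=\prod_{k\in\mathbb Z}B_{\tau^{-1}(\sigma+k)} .\tag{7}$$
In this formula $\tau$ and $B$ are regarded as functions on $\mathbb R$.

**The tails.** We take $B=\widehat A$ outside $I_1'\cup I_3'\cup I_5'$. For odd $i$, the speed on $I_i'$ is the constant $\lambda_i=c(1-\alpha_i)$. So the points $\tau^{-1}(\sigma+k)$ in $I_i'$ are the points of a progression $t_i+\lambda_i(\sigma+\mathbb Z)$ that lie in $I_i'$.

Changing $n_j$ for $j\ne i$ changes $\tau|_{I_i}$ by an integer. Hence $t_i$ can be taken to depend only on $n_i$. Let $E^i_\sigma$ be the product of the factors of (7) that come from $I_i$.

Now compare the points $\tau^{-1}(\sigma+k)$ with the points $c(\sigma+k)$. In $[0,1]\setminus\bigcup I_i$ the two sets coincide, because $\tau(t)-t/c$ is an integer there. In $I_i$ the first set has exactly $n_i$ more points than the second. Define
$$C^i_\sigma=\prod_{k_i\le k<k_{i+1}}\widehat A_{c(\sigma+k)}\qquad(1\le i\le4).$$
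These families do not depend on any $n_j$, and (7) becomes
$$\Pi_\sigma=\underbrace{E^5_\sigma C^4_\sigma}_{D^5_\sigma}\;\widehat R^{-n}\;\underbrace{C^3_\sigma E^3_\sigma C^2_\sigma}_{D^3_\sigma}\;\widehat R^{\,n}\;\underbrace{C^1_\sigma E^1_\sigma}_{D^1_\sigma}.\tag{8}$$

We prescribe $D^1,D^3,D^5$ near $\Theta$ as follows.

| $\sigma$ near | $D^1_\sigma$ | $D^3_\sigma$ | $D^5_\sigma$ | resulting $\Pi_\sigma$ |
|---|---|---|---|---|
| $0$ or $\frac12$ | $\mathrm{id}$ | $\mathrm{id}$ | $\mathrm{id}$ | $\mathrm{id}$ |
| $\frac14$ | $\mathrm{id}$ | $\eta$ | $\eta^{-1}$ | $R'$ |
| $\frac34$ | $\eta$ | $\eta^{-1}$ | $\mathrm{id}$ | $(R')^{-1}$ |

This determines smooth families $E^1,E^3,E^5$ near $\Theta$ that do not depend on any $n_j$. As $n_i\to\infty$ we have $\lambda_i\to0$. By Lemma 4 we can therefore fix $n_1,n_3,n_5$, and define $B$ on $I_1',I_3',I_5'$, so that these families are realized and $B$ is $\varepsilon_0$-close to $\widehat A$ in $C^r$.

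The loop $B$ is now fixed, and only $n$ remains free. Write $v_n$ for $v$, and put $g_n=g_{B,v_n}\in\mathcal U$.

Apply Lemma 2 in the coordinate $\tau$. By the table, $g_n$ is a stage, with integers $p',q'$ and the data of Step 3. For $d\geq3$, its core is the $g_n$-orbit of $\{\tau^{-1}(\frac14),\tau^{-1}(\frac34)\}\times\Omega'$. Moreover
$$q'=2nq+\text{const},\tag{9}$$
so the tail occupies a proportion of the period that tends to $0$.

### Step 5. Verification

We show that $f'=g_n$ satisfies (a)–(e) for every sufficiently large multiple $n$ of $\ell$.

**(a)** By (9), the rate $(2\log m_n)/q'$ tends to $\frac1{q\ell}\log\#\mathcal G$. This exceeds $h$ by (3).

**(b)** Each base orbit contains an orbit of $\phi_{v_n}^1$, and $0<v_n\le c$. So each base orbit meets every interval of length $2c$. Hence the orbit of every fibre meets $O$, and $g_n$ sees $O$.

Suppose that $f$ sees $O$. Modulo $1$, the base point moves by $\phi_{v_n}^{1/q}$, so every orbit crosses $J$. During a crossing the fibre coordinate has a constant value $x$. Every $q$-th point of the crossing lies over $J+i_0$, and these points traverse $(J+i_0)\times\{x\}$ in steps of length $c$. By (2), one of them lies in $O$.

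From now on $d\ge3$. As $n\to\infty$, we have $\alpha_2,\alpha_4\to1$. Thus $g_n$ converges in $C^\infty$ to $g_\infty=g_{B,v_\infty}$, where $v_\infty\ge0$ vanishes exactly on $\{\frac14,\frac34\}+\mathbb Z$.

These zeros are the only recurrent points of the limiting base map. They form two periodic orbits. Along the first, the fibre maps are $\widehat R,\mathrm{id},\dots,\mathrm{id}$. Along the second, they are $\widehat R^{-1},\mathrm{id},\dots,\mathrm{id}$. So every $g_\infty$-invariant measure has the form
$$\beta\,\theta_+\otimes\mu_++(1-\beta)\,\theta_-\otimes\mu_-,\qquad 0\le\beta\le1,\tag{10}$$
with $\mu_\pm$ invariant under $\widehat R$.

**(c)** By (10), (5), (4) and the variational principle,
$$h_{\rm top}(g_\infty)\le\tfrac1q\,h_{\rm top}(R|_{\Lambda_\Gamma})<h+\varepsilon .$$
By (Y), $h_{\rm top}(g_n)<h+\varepsilon$ for large $n$.

**(d)** By (5), every measure (10) is $f$-invariant and is carried by the core of $f$. By (M) and compactness, every $g_n$-invariant measure is within $\varepsilon$ of such a measure once $n$ is large.

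**(e)** Follow a point $(\tau^{-1}(\sigma),x)$, with $\sigma\in\{\frac14,\frac34\}$ and $x\in\Omega'$, for $q'$ iterates.

The factor $\widehat R^{\,n}$ in (8) accounts for $nq$ consecutive iterates over $I_2+\mathbb Z$. During them the fibre coordinate runs through the points $\widehat R^jx_+$, $0\le j\le n$, where $x_+=D^1_\sigma x$.

The factor $\widehat R^{-n}$ accounts for $nq$ consecutive iterates over $I_4+\mathbb Z$. During them the fibre coordinate runs backwards through the points $\widehat R^jx_-$, $0\le j\le n$, where $x_-=(D^5_\sigma)^{-1}\Pi_\sigma x$.

By the table,
$$(x_+,x_-)=(x,\ \eta R'x)\ \text{ if }\sigma=\tfrac14,\qquad (x_+,x_-)=(\eta x,\ (R')^{-1}x)\ \text{ if }\sigma=\tfrac34 .$$
All these points are controlled, by (6). So any invariant measure $\nu_n$ on the core of $g_n$ gives mass at least $nq/q'$ to each of the disjoint closed sets
$$(I_2+\mathbb Z)\times\Gamma\qquad\text{and}\qquad(I_4+\mathbb Z)\times\Gamma .$$

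By (9), any weak$^*$ limit of such measures $\nu_n$ gives mass $\frac12$ to each of these sets. By (M) it has the form (10). Hence $\beta=\frac12$, and $\mu_\pm$ are carried by $\Gamma$. By (5) and (4), the limit lies in $\mathcal Q$.

Since $\mathcal Q$ has diameter less than $\varepsilon/2$, compactness gives (e) for large $n$. This proves Proposition 1, and with it Theorems A and B. ∎
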